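# Curve shortening flow from continuous and Brownian loops

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two local estimates for curve shortening flow in $\mathbb R^n$ that are independent of the dimension, the self-intersections and the regularity of the curve. An arc of diameter $r$ has length at most $11r$ after time $3r^2$. Changing the curve inside a set of diameter $r$, along one arc, changes the flow after that time by area at most $50r^2$. The first estimate gives every continuous loop a flow which has finite length at positive times and is smooth at almost every time before extinction. The second shows that this flow is unique, and stable under uniform perturbations, whenever the loop can be cut into arcs whose squared diameters have arbitrarily small sum. This holds for a residual set of loops and for almost every Brownian loop.

## 1. Introduction

Let $n\ge2$ and $S^1=\mathbb R/\mathbb Z$. A smooth family of immersions $\gamma_t:S^1\to\mathbb R^n$ is a *classical* solution of curve shortening flow (CSF) when
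$$\partial_t\gamma=\kappa=\partial_s^2\gamma,$$
where $s$ is arclength. Gage and Hamilton [GH] and Grayson [G] showed that smooth embedded plane curves shrink to round points. Curves that cross themselves can become singular earlier. Altschuler and Grayson [AG] continued plane curves past such singularities by lifting them to space curves; see also [D].

The study of rough initial data began with the work of Ecker and Huisken [EH] on Lipschitz hypersurfaces. Lauer [L1] proved that the level set flow of a planar Jordan curve instantly has smooth boundary, and that it fattens exactly when the curve has positive area. His main tool bounds the length at time $t$ in terms of a coarse crossing number and the number of self-intersections. Later work treats the sphere [L2], the topologist's sine curve [LL], $L^1$ graphs [ST], and Reifenberg flat sets in any codimension [H1, H2].

These results assume embeddedness, a graph structure or flatness, and all but [EH, H1, H2] are confined to two dimensions. None applies to a typical continuous loop in $\mathbb R^n$. A planar Brownian loop, for instance, crosses itself in every time interval. In this paper we remove these assumptions.

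By a *loop* we mean a continuous map $S^1\to\mathbb R^n$. For Lipschitz loops, let $\mathcal A(\beta,\beta')$ be the infimum of the areas of Lipschitz homotopies from $\beta$ to $\beta'$. We identify loops at distance zero. For a smooth loop $\beta$ and $\varepsilon>0$, the periodic curve $u\mapsto(\beta(u),\varepsilon u)$ in $\mathbb R^{n+1}$ has a smooth flow for all time [AG]. Write $S^\varepsilon_t\beta$ for its projection to $\mathbb R^n$ at time $t$.

**Definition 1.1.** An *approximating sequence* for a loop $\gamma$ consists of smooth loops $\beta_k\to\gamma$, converging uniformly, and positive numbers $\varepsilon_k\to0$. A family $(\gamma_t)_{t>0}$ of Lipschitz loops is a *limit flow* of $\gamma$ if, for some approximating sequence, $\mathcal A(S^{\varepsilon_k}_t\beta_k,\gamma_t)\to0$ for every $t>0$.

No relation between $\beta_k$ and $\varepsilon_k$ is required. Limits of classical flows are included, by Corollary 4.4.

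**Theorem 1.2.** *Every approximating sequence of every loop has a subsequence converging to a limit flow $\gamma_t$, which is continuous in $t$. There are $T\in[0,\infty)$ and an open set $G\subset(0,T)$ such that:*

1. *$\gamma_t$ is a classical flow on each component of $G$;*
2. *$(0,T)\setminus G$ has zero $\frac12$-dimensional Hausdorff measure;*
3. *$\gamma_t$ is a constant loop for $t>T$.*

A *partition* is a division of $S^1$ into finitely many closed arcs $I_j$, at least two in number. Given a loop $\gamma$, we always write $r_j=\operatorname{diam}\gamma(I_j)$. The *quadratic measure* of $\gamma$ is
$$\mu(\gamma)=\lim_{\rho\to0}\ \inf\Big\{\sum_j r_j^2:\ \max_j r_j\le\rho\Big\}.$$
It takes over the role that area plays in [L1].

**Theorem 1.3.** *Any two limit flows of a loop $\gamma$ satisfy $\mathcal A(\gamma_t,\gamma_t')\le100\,\mu(\gamma)$ for all $t>0$. If $\mu(\gamma)=0$, then:*

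1. *$\gamma$ has exactly one limit flow, and every approximating sequence converges to it;*
2. *if loops $\gamma^k$ converge uniformly to $\gamma$, then any limit flows of $\gamma^k$ converge to that of $\gamma$ at each $t>0$.*

The classical curves in Theorem 1.2 are determined by their $\mathcal A$-classes (Lemma 6.1), so this is uniqueness of the smooth curves themselves. The first assertion is sharp up to the constant (Remark 7.1). We do not claim that $\mu(\gamma)=0$ is necessary. In particular, Theorem 1.3 does not replace the exact criterion of [L1] for embedded approximations of planar Jordan curves.

The loops with $\mu=0$ form a dense $G_\delta$ in the space of all loops. They also carry the Brownian measure, although Brownian paths have infinite $2$-variation.

**Theorem 1.4.** *Let $B$ be a Brownian loop (bridge) in $\mathbb R^n$. Almost surely $\mu(B)=0$. Thus $B$ has a unique limit flow, and every approximating sequence converges to it.*

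It follows that whenever random polygons converge in law to $B$, their flows converge in law to the flow of $B$. This contrasts with differential equations driven by Brownian motion, whose solutions depend on the Lévy area of the approximations [Ly].

Some loops, such as those that run along a path and then retrace it, vanish instantly. In the main cases of interest nothing is lost at time zero.

**Theorem 1.5.** *Let $\gamma$ be a Jordan curve in $\mathbb R^n$ or, almost surely, a Brownian loop. Then every limit flow has $T>0$. As $t\to0$ in $G$, the smooth curves $\gamma_t$ can be parametrized so as to converge uniformly to $\gamma$.*

### 1.1. Two estimates using partitions

Write $\mathscr L$ for length. The first estimate strengthens the main estimate of [L1]; see Remark 3.2.

**Theorem 1.6.** *Let $\gamma_t$ be a classical flow starting from a smooth immersed loop $\gamma$, or the classical part of the flow given by Theorem 1.2 for an arbitrary loop $\gamma$. For every partition,*
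$$\mathscr L(\gamma_t)\le11\sum_j r_j\qquad\text{whenever } t>3\max_j r_j^2 .$$

The second is our main estimate.

**Theorem 1.7.** *Let $\gamma,\gamma'$ be loops with $\|\gamma-\gamma'\|_\infty\le\delta$. For every partition, any limit flows of $\gamma$ and $\gamma'$ satisfy*
$$\mathcal A(\gamma_t,\gamma'_t)\le100\sum_j(r_j+2\delta)^2\qquad\text{whenever } t>3\max_j(r_j+2\delta)^2 .$$

### 1.2. Outline of the proof of Theorem 1.7

CSF does not increase the area between two curves. This fact underlies the use of lifted curves in [AG] and in Perelman's work [P, MT]. It is not enough here, because uniformly close curves can be arbitrarily far apart in area.

Suppose that two curves differ only along one arc, inside a set of diameter $r$. We pin both curves at the ends of this arc and let them flow for time $3r^2$. Outside the arc the pinned flows coincide. Inside, the length estimate makes both arcs short, so they end up within area $O(r^2)$ of each other.

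A pin creates a corner, and a corner carries total curvature less than $\pi$. Each pin therefore moves the flow by area at most $\pi$ per unit time, however wild the curve is. (For graphs in the plane, the bound on the flux of area by an angle is central to [ST].) Changing the arcs of a partition one at a time gives the theorem. The arcs may have very different sizes, which is essential in the Brownian case.

### 1.3. Outline of sections

In §2 we study the quadratic measure, and in §3 we prove the local length estimate. The area distance between lifted curves is treated in §4 and the pinning argument in §5. Existence, uniqueness and convergence to the initial loop are proved in §6, §7 and §8.

## 2. The quadratic measure

In this section we exhibit loops with $\mu=0$.

**Proposition 2.1.** *A loop has $\mu=0$ if and only if $\inf\sum r_j^2=0$, the infimum being over all partitions. Such loops form a dense $G_\delta$ in the uniform topology. They include all loops of finite $p$-variation with $p<2$.*

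*Proof.* The first statement holds because $\max r_j^2\le\sum r_j^2$. For a fixed partition, $\sum r_j^2$ is continuous in $\gamma$, so we obtain a $G_\delta$. Finite $p$-variation gives $\sum r_j^2\le C\max r_j^{2-p}$. This proves the last statement, and density follows. $\square$

The next result is close to Lévy's theorem that the planar Brownian path has zero area [Le], and to the variation estimates of [T]. We include the short proof.

**Proposition 2.2.** *Almost surely $\mu(B)=0$.*

*Proof.* Write $B(u)=W(u)-uW(1)$, where $W$ is a Brownian motion, and put $o(I)=\operatorname{diam}W(I)$. The following hold almost surely.

(a) For almost every $u$ we have $\liminf_{h\downarrow0}o([u,u+h])^2/h=0$.

Indeed, for fixed $u$ and $\eta>0$, the event $o([u,u+h])^2\le\eta h$ has positive probability independent of $h$. By Blumenthal's law it occurs almost surely for arbitrarily small $h$. Now apply Fubini's theorem.

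(b) For every interval $I$, the sum of $o(D)^2$ over the dyadic intervals $D$ of length $2^{-m}$ meeting $I$ has upper limit at most $c|I|$ as $m\to\infty$. Here $c=\mathbb E\,o([0,1])^2$.

Indeed, the sum over those $D$ contained in a fixed dyadic interval $I$ has mean $c|I|$ and variance $O(2^{-m})$, so it converges almost surely. The general case follows by covering.

Fix $\eta>0$. By (a) and Vitali's theorem there are finitely many disjoint intervals $I$, with $|I|\le\eta$ and $o(I)^2\le\eta|I|$, which cover all but measure $\eta$ of $[0,1]$. Cut the remaining intervals along a fine dyadic grid. By (b) we obtain a partition of mesh at most $\eta$ with $\sum o(I_j)^2\le(1+2c)\eta$. Since $\operatorname{diam}B(I_j)\le o(I_j)+|W(1)||I_j|$, the result follows from Proposition 2.1. $\square$

## 3. The length of a small arc

In this section we prove the estimate behind Theorem 1.6. No boundary conditions are needed. Throughout the paper $\mathbf T$ is the unit tangent, and flows are parametrized so that $\partial_t\Gamma=\kappa$. Thus $\partial_t\,ds=-|\kappa|^2ds$.

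**Lemma 3.1.** *Let $\Gamma:[a,b]\times[0,t_1]\to\mathbb R^N$ be a smooth solution of CSF whose initial arc lies in a closed ball of radius $r$. If $3r^2\le t\le t_1$, then the arc has length at most $11r$ at time $t$.*

*Proof.* Center the ball at the origin. Put $t_*=3r^2$ and $\tau=t+r^2$, and define
$$g=\frac r{\sqrt\tau}\exp\Big(-\frac{|\Gamma|^2}{4\tau}\Big).$$
Since $\partial_t\Gamma=\partial_s^2\Gamma$, direct differentiation gives
$$(\partial_t-\partial_s^2)g=\frac{|\Gamma|^2-\langle\Gamma,\mathbf T\rangle^2}{4\tau^2}\,g\ge0 .$$
Let $\ell_a(u,t)$ and $\ell_b(u,t)$ be the lengths at time $t$ of the arcs $[a,u]$ and $[u,b]$. Both are nonincreasing in $t$. Therefore
$$h=e^{t/t_*}\big(e^{-\ell_a/\sqrt{t_*}}+e^{-\ell_b/\sqrt{t_*}}\big)$$
satisfies $\partial_th\ge h/t_*=\partial_s^2h$.

We have $g\ge e^{-1/4}$ at $t=0$, and $h\ge1$ at $u=a,b$. The maximum principle gives $g+h\ge e^{-1/4}$ everywhere.

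At time $t_*$ we have $g\le\frac12$. Let $L$ be the length of the arc at that time. Evaluating at its midpoint,
$$2\exp\Big(1-\frac L{2\sqrt{t_*}}\Big)\ge e^{-1/4}-\frac12>2e^{-2}.$$
Hence $L<6\sqrt{t_*}<11r$, and the length does not increase afterwards. $\square$

Summing over a partition proves Theorem 1.6 for classical flows.

**Remark 3.2.** Let $n=2$ and $r=\sqrt{t/3}$. Let $M_{r/3}(\gamma)$ be the largest number of times that $\gamma$ crosses a strip of width $r/3$, as in [L1]. Cut $\gamma$ into arcs of diameter $r$, with one smaller arc left over. Each full arc crosses a strip of the square grid of width $r/3$, and at most $C(1+\operatorname{diam}\gamma/r)$ such strips meet $\gamma$. Thus
$$\mathscr L(\gamma_t)\le C(\operatorname{diam}\gamma+r)\big(M_{r/3}(\gamma)+1\big)$$
with $C$ universal. This gives the global length estimate of [L1] without the self-intersection term.

## 4. Ramps and the area distance

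In this section we collect the stability properties of lifted curves. Lemma 4.1 and the first part of Lemma 4.2 are versions of facts in [AG, P, MT].

Fix $p\in\mathbb R^N$ and a unit vector $v$. A *ramp* is a smooth map $\Gamma:\mathbb R\to\mathbb R^N$ with
$$\Gamma(u+1)=\Gamma(u)+p,\qquad\langle\Gamma_u,v\rangle>0 .$$
Lengths and integrals are taken over one period. We use the standard short-time theory for periodic curves: solutions exist, are unique, depend smoothly on the data, and continue with bounds on all derivatives while the curvature is bounded.

Let $V$ be the variation field of a smooth family of flows. Write $V=w+a\mathbf T$ with $w$ normal, and let $\nabla$ be the normal part of $\partial_s$. The variation of $\kappa$ is $(V_s^\perp)_s-\langle V_s,\mathbf T\rangle\kappa$, whose normal part is $\nabla^2w+\langle w,\kappa\rangle\kappa+a\nabla\kappa$. Since $\partial_t\mathbf T=\nabla\kappa$, we obtain
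$$(\partial_tw)^\perp=\nabla^2w+\langle w,\kappa\rangle\kappa.\tag{4.1}$$
Consequently, for $\eta>0$, the function $w_\eta=(|w|^2+\eta^2)^{1/2}$ satisfies
$$\partial_tw_\eta\le\partial_s^2w_\eta+|\kappa|^2w_\eta.\tag{4.2}$$
Integrating and letting $\eta\to0$ shows that $\int|w|\,ds$ is nonincreasing for every periodic solution of (4.1). Translation in time shows that $\kappa$ is one such solution.

**Lemma 4.1.** *The flow $\Phi_t\Gamma$ of a ramp exists for all $t\ge0$ and consists of ramps.*

*Proof.* The function $f=\langle\mathbf T,v\rangle$ solves $\partial_tf=\partial_s^2f+|\kappa|^2f$, so its minimum does not decrease. Comparison with (4.2) for $w=\kappa$ gives $|\kappa|\le Cf\le C$. $\square$

For ramps with the same $p$ and $v$, define
$$d(\Gamma,\Gamma')=\inf\int_0^1\!\!\int|(\partial_\lambda\Gamma^\lambda)^\perp|\,ds\,d\lambda,$$
the infimum being over piecewise smooth paths of ramps joining them. The integral is the area of the homotopy. Hence, if $\pi$ is an orthogonal projection onto $\mathbb R^n$ with $\pi p=0$, then
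$$\mathcal A(\pi\Gamma,\pi\Gamma')\le d(\Gamma,\Gamma').$$
Convex combinations of ramps are ramps, so
$$d(\Gamma,\Gamma')\le\frac12\int_0^1|\Gamma-\Gamma'|\,(|\Gamma_u|+|\Gamma'_u|)\,du.\tag{4.3}$$
The same inequality holds for $\mathcal A$ and Lipschitz loops.

**Lemma 4.2.** *We have $d(\Phi_t\Gamma,\Phi_t\Gamma')\le d(\Gamma,\Gamma')$. Moreover, every smooth family of ramps $P_\tau$, $0\le\tau\le t$, satisfies*
$$d(P_t,\Phi_tP_0)\le\int_0^t\!\!\int|(\partial_\tau P)^\perp-\kappa|\,ds\,d\tau.$$

We call the last integral the *defect* of $P$.

*Proof.* For the first statement, apply the flow to a path of ramps and use the monotonicity of $\int|w|\,ds$.

For the second, fix $\tau$. Along the flow $t'\mapsto\Phi_{t'}P_\tau$, the field $w=(\partial_\tau\Phi_{t'}P_\tau)^\perp-\kappa$ solves (4.1). Its initial value is $(\partial_\tau P)^\perp-\kappa$. Its value at $t'=t-\tau$ is the normal velocity of the path $\tau\mapsto\Phi_{t-\tau}P_\tau$, which joins $\Phi_tP_0$ to $P_t$. Use monotonicity again and integrate in $\tau$. $\square$

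To compare different values of $\varepsilon$, we add a coordinate.

**Lemma 4.3.** *Let $\Gamma$ be a smooth flow of closed or periodic curves on $[0,t]$, with length $L(\tau)$. Let $\sigma(u,\tau)$ be the signed arclength from $u=0$, divided by $L(\tau)$. For $\Delta>0$, the family $(\Gamma,\Delta\sigma)$ has defect at most*
$$\Delta\Big(L(0)+\sqrt{t\,L(0)/L(t)}\Big).$$

*Proof.* Put $E=\int|\kappa|^2ds=-L'$ and $\tilde L=(L^2+\Delta^2)^{1/2}$. The lifted curve has length element $(\tilde L/L)\,ds$ and curvature $(L/\tilde L)^2(\kappa,0)$. Its velocity is $(\kappa,\Delta\partial_\tau\sigma)$, where $|\partial_\tau\sigma|\le E/L$. The normal part of the last coordinate vector has length $L/\tilde L$. The defect per unit time is therefore at most
$$\frac{\Delta^2}{\tilde LL}\int|\kappa|\,ds+\Delta E\le\Delta\sqrt{E/L}+\Delta E .$$
Integrate, using $\int_0^tE\le L(0)$ and the Cauchy–Schwarz inequality. $\square$

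**Corollary 4.4.** *Let $\beta$ be a smooth loop and $t>0$. For $0<\varepsilon'\le\varepsilon\le1$,*
$$\mathcal A(S^\varepsilon_t\beta,S^{\varepsilon'}_t\beta)\le C(\beta,t)\sqrt\varepsilon .$$
*If $\beta$ has a classical flow $\beta_\tau$ on $[0,t]$, then $\mathcal A(S^\varepsilon_\tau\beta,\beta_\tau)\to0$ as $\varepsilon\to0$, uniformly on $[0,t]$.*

*Proof.* Suppose first that $\varepsilon/2\le\varepsilon'\le\varepsilon$. Lift the flow of $(\beta,\varepsilon u)$ with $\Delta=\varepsilon'$. Lift the flow of $(\beta,\varepsilon'u)$ with $\Delta=\varepsilon$, and exchange its last two coordinates. Both lifts are families of ramps in $\mathbb R^n\times\mathbb R^2$, with $p=(0,\varepsilon,\varepsilon')$ and $v=(0,1,1)/\sqrt2$.

By (4.3) their initial distance is $O(\varepsilon)$. The two flows have length at least $\varepsilon/2$, so both defects are $O(\sqrt\varepsilon)$. Lemma 4.2 gives the estimate in this case, and dyadic summation gives it in general.

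For the last statement, compare $(\beta_\tau,\varepsilon\sigma)$ with the flow of $(\beta,\varepsilon u)$. The initial distance and the defect are both $O(\varepsilon)$. $\square$

Thus, if $\beta_k\to\gamma$ have classical flows on $[0,t]$, we can choose $\varepsilon_k\to0$ so that these flows and $S^{\varepsilon_k}_\tau\beta_k$ have the same limits for $0<\tau\le t$.

## 5. The pinning lemma

In this section we bound the effect of changing one arc. The bound does not involve the length of either curve.

**Lemma 5.1.** *Let $\Gamma,\Gamma'$ be ramps with the same $p$ and $v$ which agree outside $I+\mathbb Z$, where $I=[a,b]$ and $b-a<1$. Suppose that $\operatorname{diam}(\Gamma(I)\cup\Gamma'(I))<r$. Then*
$$d(\Phi_t\Gamma,\Phi_t\Gamma')\le50r^2\qquad\text{for all }t\ge3r^2 .$$

*Proof.* By Lemma 4.2 it suffices to treat $t_*=3r^2$. Enlarge $I$ slightly so that the ramps agree near $a$ and $b$. After a common $C^1$-small change, we may assume that they are affine near these points. By (4.3) and Lemma 4.2, this has an arbitrarily small effect on the distance to be estimated.

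**Step 1: the pinned flows.** Extend $\Gamma|_{[a,b]}$ to $\mathbb R$ by repeated point reflection in its endpoints. Up to rescaling the parameter, the result is a smooth ramp with direction $v$ and a new period. Its flow exists for all time. By uniqueness the flow keeps the reflection symmetries, so it fixes $\Gamma(a)$ and $\Gamma(b)$.

Do the same on $[b,a+1]$. Join the two evolving arcs and extend with period $p$, to obtain a family $P_t$ with $P_0=\Gamma$. It is smooth on each of the closed strips $[a,b]\times[0,t_*]$ and $[b,a+1]\times[0,t_*]$, and solves CSF there. It satisfies $\langle P_u,v\rangle\ge c>0$ on both.

Define $P'_t$ from $\Gamma'$ in the same way. Then $P_t=P'_t$ outside $I+\mathbb Z$. The maximum principle, applied to linear functions, keeps $P_t(I)$ and $P'_t(I)$ in the convex hull of $\Gamma(I)\cup\Gamma'(I)$. By Lemma 3.1, both arcs have length at most $11r$ at time $t_*$.

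Let $P^\rho$ and $P'^\rho$ be the convolutions in $u$ with a nonnegative mollifier supported in $[-\rho,\rho]$. These are smooth families of ramps. As $\rho\to0$, (4.3) gives
$$d(P^\rho_0,\Gamma)+d(P'^\rho_0,\Gamma')=o(1),\qquad d(P^\rho_{t_*},P'^\rho_{t_*})\le11r^2+o(1).\tag{5.1}$$

**Step 2: the cost of a pin.** We claim that the defect of $P^\rho$ on $[0,t_*]$ is at most $2\pi t_*+o(1)$. The error terms below may depend on $P$, but they are uniform in $t$.

At parameter distance at least $\rho$ from the pins, the integrand of the defect tends to zero uniformly. On $[a-\rho,a+\rho]$ the velocity is bounded and the length is $O(\rho)$. So it remains to estimate the total curvature there.

Let $\xi_\pm$ be the one-sided derivatives of $P_t$ at $a$. Let $h(u)$ be the primitive of the mollifier centered at $a$, which increases from $0$ to $1$ with $h'=O(1/\rho)$. Then
$$P^\rho_u=(1-h)\xi_-+h\xi_++O(\rho),\qquad P^\rho_{uu}=h'(\xi_+-\xi_-)+O(1).$$
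Since $\langle\xi_\pm,v\rangle\ge c$, the total curvature is
$$\int_{a-\rho}^{a+\rho}\frac{|P^\rho_u\wedge P^\rho_{uu}|}{|P^\rho_u|^2}\,du
=\int_0^1\frac{|\xi_-\wedge\xi_+|}{|(1-h)\xi_-+h\xi_+|^2}\,dh+O(\rho).$$
The last integral is the angle between $\xi_-$ and $\xi_+$, which is less than $\pi$. The same holds at $b$, and the claim follows. It applies equally to $P'^\rho$.

**Step 3.** Combine the claim with (5.1) and Lemma 4.2, and let $\rho\to0$. This gives
$$d(\Phi_{t_*}\Gamma,\Phi_{t_*}\Gamma')\le4\pi t_*+11r^2=(12\pi+11)r^2<50r^2.\qquad\square$$

## 6. Existence and smoothness of limit flows

In this section we prove Theorem 1.2 and finish the proof of Theorem 1.6. We first check that the identification of loops at distance zero loses nothing at smooth times.

**Lemma 6.1.** *Let $c_1,c_2$ be slices of classical flows at interior times. If $\mathcal A(c_1,c_2)=0$, then they differ by an orientation-preserving reparametrization. Neither is at distance zero from a constant loop.*

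*Proof.* Locally the flow is a graph solving $f_t=f_{xx}/(1+|f_x|^2)$, so each slice is real analytic [F]. Parametrize the slices on $\mathbb R$ by arclength. If two compact embedded subarcs have infinitely many common points, then analytic continuation shows that the two parametrizations differ everywhere by $s\mapsto\pm s+a$.

For two subarcs of the same curve the minus sign is impossible, since the derivative would vanish at $a/2$. Hence each $c_i$ is an $m_i$-fold cover of a closed curve with finitely many multiple points.

The current $\omega\mapsto\int_{c_i}\omega$ is therefore nonzero, and it determines this curve, its orientation and $m_i$. By Stokes' theorem, loops at distance zero define the same current. $\square$

*Proof of Theorems 1.2 and 1.6.* Let $\Gamma^k$ be the flow of $(\beta_k,\varepsilon_ku)$, and let $\pi$ be the projection to $\mathbb R^n$. Let $L_k(t)$ be the length of $\Gamma^k_t$, and put $E_k=\int|\kappa|^2ds=-L_k'$. By Lemma 3.1, every partition gives
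$$\limsup_kL_k(t)\le11\sum_jr_j\qquad\text{for }t>3\max_jr_j^2.\tag{6.1}$$
Since $\gamma$ is uniformly continuous, $L_k(t)$ is bounded in $k$ for each $t>0$.

**Step 1: compactness.** The loops $\pi\Gamma^k_t$ stay in a fixed ball, by the maximum principle. For fixed $t>0$, parametrize them with constant speed. By the Arzelà–Ascoli theorem and (4.3), every subsequence has a further subsequence converging in $\mathcal A$ to a Lipschitz loop. For $t<t'$ we also have
$$\mathcal A(\pi\Gamma^k_t,\pi\Gamma^k_{t'})\le\int_t^{t'}\!\!\int|\kappa|\,ds\,d\tau\le L_k(t)\sqrt{t'-t}.$$
A diagonal argument now gives a limit flow $\gamma_t$, continuous in $t$. By Helly's theorem we may assume also that $L_k$ converges pointwise to a nonincreasing function $L$.

Suppose that $\gamma$ lies in the open ball of radius $R$ about the origin. For fixed $m$ and large $k$, an arc consisting of $m$ periods of $\Gamma^k_0$ lies in a ball of radius $R$. Lemma 3.1 gives $mL(3R^2)\le11R$ for every $m$. Hence $T=\inf\{t>0:L(t)=0\}$ is finite, and (3) holds.

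**Step 2: smoothness.** Let $G$ be the set of $t\in(0,T)$ with a neighbourhood on which some subsequence of $\Gamma^k$ converges smoothly, after reparametrization and translation in the last coordinate. This set is open.

The last coordinate of $\Gamma^k$ is monotone and increases by $\varepsilon_k$ per period. So any such limit is a classical flow of closed curves in $\mathbb R^n$, and it represents $\gamma_t$. By Lemma 6.1 these local flows agree on overlaps. This proves (1), and (6.1) completes the proof of Theorem 1.6.

For (2) we use Leray's argument from the theory of the Navier–Stokes equations. Put $X_k^2=\int|\nabla\kappa|^2ds$ and $M_k=\max|\kappa|^2$. Equation (4.1) for $\kappa$ gives
$$E_k'=-2X_k^2+\int|\kappa|^4ds,\qquad M_k'\le2M_k^2\quad\text{a.e.}$$
Integration along the curve gives $M_k\le E_k/L_k+2E_k^{1/2}X_k$. Therefore
$$E_k'+X_k^2\le E_k^2/L_k+E_k^3.\tag{6.2}$$

Let $\mathcal E=\liminf_kE_k$. By Fatou's lemma, $\mathcal E$ is locally integrable on $(0,\infty)$. Fix $t_1\in(0,T)$. Near $t_1$ we have $L_k\ge L_*>0$ for large $k$.

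Take $t_0<t_1$ close to $t_1$, so that $E_*=\frac15(t_1-t_0)^{-1/2}\ge1/L_*$. Suppose that $\mathcal E(t_0)<E_*$, and pass to a subsequence with $E_k(t_0)\le E_*$. While $E_k\le2E_*$, the right side of (6.2) is at most $12E_*^3$. So $E_k\le2E_*$ on $J=[t_0,\,t_0+2(t_1-t_0)]$.

It follows that $\int_JX_k^2$ and $\int_JM_k$ are bounded. Hence $M_k$ is bounded at some time in the first quarter of $J$. Gronwall's inequality for $M_k'\le2M_k^2$ bounds it on the rest of $J$. Bounds on all derivatives near $t_1$ follow, and so $t_1\in G$.

Thus every $t_1\in(0,T)\setminus G$ satisfies
$$\int_{t_1-h}^{t_1}\mathcal E\,dt\ge\tfrac25\sqrt h\qquad\text{for all small }h>0 .$$
For a locally integrable function, the set of such points has zero $\frac12$-dimensional Hausdorff measure [EG, §2.4.3]. $\square$

## 7. Uniqueness

In this section we sum the pinning lemma over a partition.

*Proof of Theorem 1.7.* Choose $\eta>0$ so small that $t>3\max_j(r_j+2\delta+4\eta)^2$. Enlarge the arcs $I_j$ to proper arcs $I_j'$ with $\operatorname{diam}\gamma(I'_j)<r_j+\eta$. Let $\phi_j$ be a smooth partition of unity with $\phi_j$ supported in $I_j'$. Fix a smooth loop $\beta$ with $\|\beta-\gamma\|_\infty<\eta$.

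Let $\alpha$ be any smooth loop with $\|\alpha-\gamma\|_\infty<\delta+\eta$, and let $\varepsilon<\eta$. The loops
$$\alpha_j=\alpha+(\phi_1+\dots+\phi_j)(\beta-\alpha)$$
lead from $\alpha_0=\alpha$ to $\beta$, and each lies within $\delta+\eta$ of $\gamma$.

The ramps $(\alpha_{j-1},\varepsilon u)$ and $(\alpha_j,\varepsilon u)$ differ only over $I_j'$. There the union of their images has diameter less than $r_j+2\delta+4\eta$. By Lemma 5.1 and the triangle inequality,
$$\mathcal A(S^\varepsilon_t\alpha,S^\varepsilon_t\beta)\le50\sum_j(r_j+2\delta+4\eta)^2 .$$

This applies to all late terms of the approximating sequences that define $\gamma_t$ and $\gamma_t'$. Let $\varepsilon_k$ and $\varepsilon_k'$ be their parameters. Since $\beta$ is fixed, Corollary 4.4 gives $\mathcal A(S_t^{\varepsilon_k}\beta,S_t^{\varepsilon'_k}\beta)\to0$. Let $k\to\infty$ and then $\eta\to0$. $\square$

*Proof of Theorems 1.3 and 1.4.* Taking $\delta=0$ in Theorem 1.7 gives the bound by $100\mu(\gamma)$. If $\mu(\gamma)=0$, then all limit flows coincide, and (1) follows from the compactness in Theorem 1.2. For (2), fix a partition with $\sum r_j^2$ small and apply Theorem 1.7 with $\delta=\|\gamma^k-\gamma\|_\infty\to0$. Theorem 1.4 now follows from Proposition 2.2. $\square$

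**Remark 7.1.** Let $J$ be a planar Jordan curve of area $m(J)>0$, and approximate it by smooth Jordan curves from inside and from outside. Their flows lose area at rate $2\pi$ until they vanish [GH, G]. By Corollary 4.4, and Stokes' theorem applied to $x\,dy$, we obtain two limit flows at distance at least $m(J)$ for small $t$.

Now let $J$ be Osgood's curve [O]. At each stage of its construction, $J$ is a finite union of segments and of arcs lying in small squares, and the total area of the squares tends to $m(J)$. Thus $\mu(J)\le2m(J)$. So the bound in Theorem 1.3 is sharp up to the constant, and finiteness of $\mu$ does not imply uniqueness.

## 8. Convergence to the initial loop

In this section we prove Theorem 1.5, using the following property of a loop $\gamma$.

$(*)$ For every $\eta>0$ there is a smooth closed $1$-form $\omega$, defined near the image of $\gamma$, such that $\int_\gamma\omega=1$ and $\big|\int_{\gamma|[0,u]}\omega-u\big|<\eta$ for $0\le u\le1$.

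**Lemma 8.1.** *Jordan curves satisfy $(*)$, and so does almost every Brownian loop.*

*Proof.* A continuous map $\Theta$ from the image of $\gamma$ to $\mathbb R/\mathbb Z$ extends to a neighbourhood, where it can be uniformly approximated by a smooth map. The differential of that map is a closed form. Its integrals along $\gamma$ approximate the increments of the lift of $\Theta\circ\gamma$, and its total integral is the degree. For a Jordan curve, take $\Theta=\gamma^{-1}$.

For the Brownian loop we use Burdzy's theorem [B]: a planar Brownian motion $W$ almost surely has a time $u\in(0,1)$ with $W([0,u))\cap W((u,1])=\emptyset$. By projection, the same is true in $\mathbb R^n$.

Let $[a,b]\subset[0,1]$ have length less than $1$. The law of the increments of $B$ on $[a,b]$ is absolutely continuous with respect to that of Brownian motion. So we can choose $u\in(a,b)$, measurably in terms of these increments, with
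$$B([a,u])\cap B([u,b])=\{x\},\qquad x=B(u).$$
Almost surely $x\ne B(a),B(b)$, since points are polar. Given the increments on $[a,b]$, the rest of the loop is a Brownian bridge. Its image $K$ therefore misses $x$ almost surely.

Choose a continuous $\phi:\mathbb R^n\to[0,1]$ with $\phi(x)=0$ and $\phi=1$ on $K$. Put $\Theta=\phi$ modulo $1$ on $B([u,b])$, and $\Theta=0$ on $B([a,u])\cup K$. The definitions agree on the overlaps, so $\Theta$ is continuous. The lift of $\Theta\circ B$ is $0$ before $a$, lies in $[0,1]$ on $[a,b]$, and is $1$ after $b$.

Do this for $m\geq 2$ equal intervals covering $[0,1]$. The average of the lifts is within $1/m$ of the identity. For large $m$, the average of the corresponding forms satisfies $(*)$. $\square$

*Proof of Theorem 1.5.* Fix $\eta>0$, a form $\omega$ as in $(*)$, and a smooth loop $\beta$ with $\|\beta-\gamma\|_\infty<\eta$. Let $\Gamma=\Gamma^k$ and $\pi$ be as in §6. Below, $k$ is large, $t$ is small, and $C$ is independent of both.

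For each $x\in\mathbb R^n$, the function $|\pi\Gamma-x|^2+2t$ is a supersolution of the heat equation along the flow. So $\pi\Gamma_t$ stays within $\sqrt{2t}$ of the image of $\beta_k$, and hence in a fixed compact subset of the domain of $\omega$.

Let $\theta(u,t)$ be the primitive of $(\pi\Gamma)^*\omega$ with $\theta(0,0)=0$. Then $\theta(u+1,t)=\theta(u,t)+1$, and
$$|\theta(u,0)-u|\le2\eta,\qquad|\partial_s\theta|+|(\partial_t-\partial_s^2)\theta|\le C .$$

Let $\varphi$ solve $\partial_t\varphi=\partial_s^2\varphi$, with $\varphi(u,0)=u$ and $\varphi-u$ periodic. Its derivative $\partial_s\varphi$ solves $\partial_tf=\partial_s^2f+|\kappa|^2f$, so it stays positive. Thus $\varphi(\cdot,t)$ is a reparametrization of $S^1$.

Let $\varpi$ be the modulus of continuity of $\gamma$. The functions $\theta-\varphi$ and $\pi\Gamma-\beta\circ\theta$ are periodic, and the heat operator applied to each is bounded by $C$. The maximum principle gives
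$$|\theta-\varphi|\le2\eta+Ct,\qquad|\pi\Gamma-\beta\circ\theta|\le2\eta+\varpi(2\eta)+Ct .$$
Consequently
$$|\pi\Gamma-\gamma\circ\varphi|\le3\eta+2\varpi(2\eta+Ct)+Ct .$$

Since $\gamma$ is not constant, this bounds $L_k(t)$ from below for small $t$, so $T>0$. For $t\in G$, a subsequence of $\pi\Gamma^k_t$ converges smoothly to $\gamma_t$ after reparametrization. So the same bound holds, up to an arbitrarily small error, for a suitable parametrization of $\gamma_t$. Let $t\to0$ and then $\eta\to0$. $\square$
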